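\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Fid}{\mathrm{Fid}}
\newcommand{\congest}{\textsc{Congest}}

\title{Detecting a Triangle (Quantumly) with Bounded Bandwidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a quantum distributed algorithm sending $O(\log n)$ qubits per
edge per round needs $\Omega(\sqrt{\log n})$ rounds to decide whether an
$n$-vertex network contains a triangle. To our knowledge, no bound that grows
with $n$ was known for quantum algorithms; for classical ones, Assadi and
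Sundaresan have shown a bound of $\Omega(\log\log n)$.
With $b$ qubits per message our bound is
$\Omega(\min\{\sqrt{\log n},\log_b n\})$. It holds even when the network is a
tree with at most one extra edge, and it is optimal for planar networks once
$b\ge 2^{\sqrt{\log n}}$. It extends to every fixed connected pattern that has
a cycle, so trees are the only connected patterns that quantum algorithms can
detect in a constant number of rounds.
\end{abstract}

\section{Introduction}

Deciding whether a network contains a triangle is about as local as a
distributed problem can be. One round suffices if each vertex may send the
names of all its neighbors along every edge. In the \congest\ model, however,
an edge carries only $O(\log n)$ bits per round. The number of rounds needed
there is a long-standing open question \cite[Open Problem 2.2]{survey}, and
even less is known when the messages are quantum.

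Izumi and Le Gall~\cite{il} gave the first sublinear classical algorithm, and
Chang, Pettie, Saranurak, and Zhang~\cite{cpsz} reduced the number of rounds to
$\tilde O(n^{1/3})$, where $\tilde O$ hides logarithmic factors.
Lower bounds have been harder to find. Reductions from two-party communication
complexity give nothing, since one side of any cut sees all three edges of a
triangle. Moreover, Eden, Fiat, Fischer, Kuhn, and Oshman~\cite{effko} showed
that a polynomial lower bound would imply new circuit lower bounds. For years
only one-round algorithms had been ruled out~\cite{ackl,fgko}, until Assadi and
Sundaresan~\cite{as} proved that $\Omega(\log\log n)$ rounds are necessary.

Quantum messages lead to faster algorithms. Izumi, Le Gall, and
Magniez~\cite{ilm} detect a triangle in $\tilde O(n^{1/4})$ rounds, and
Censor-Hillel, Fischer, Le Gall, Leitersdorf, and Oshman~\cite{cfllo} improved
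this to $\tilde O(n^{1/5})$. Polynomial quantum lower bounds are known for all
longer cycles~\cite{flmt}, but they rest on two-party reductions. As far as we
know, it has remained open whether a quantum algorithm can detect a triangle in
a constant number of rounds.

\vskip 1ex
\noindent{\it Classical versus quantum lower bounds\ }
The classical arguments fix some of the messages and study the distribution of
the input conditioned on them. A quantum algorithm has no transcript on which
to condition. A vertex can spread an entangled state over its neighbors, call
it back later, and check that no one has kept a copy. Nor can the messages
sent to different neighbors be treated as independent given some classical
information. A vertex of degree $d$ can distribute the antisymmetric state of
$d$ systems using only $\lceil\log d\rceil$ qubits per edge, and any two shares
of that state are far from every mixture of product states~\cite{ckmr}.

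\vskip 1ex
\noindent{\it Our results\ }
We prove that quantum triangle detection with bandwidth $b\ge\log n$ requires
$\Omega(\min\{\sqrt{\log n},\log_b n\})$ rounds. The algorithm may err with
probability $1/3$ and use shared randomness, and each vertex may know the
identifiers of its neighbors. As is standard, the vertices start without
entanglement. Classical algorithms are a special case, so for logarithmic
bandwidth the bound is also exponentially larger than that of~\cite{as}.

The hard networks are connected and have at most one cycle. For planar networks
a classical algorithm uses $O(\log_b n)$ rounds, so our bound is optimal for
them when $2^{\sqrt{\log n}}\le b\le n$. The proof applies unchanged to any
fixed connected pattern that contains a cycle. Since trees can be detected in
constant time~\cite{kr}, this determines which connected patterns have
constant-round quantum algorithms.

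Our approach has parallels with the lower bound of Beame, Liew, and
P\v{a}tra\c{s}cu~\cite{blp} for finding the median, another problem for which
communication complexity with unlimited rounds is of no help. They hide the
subproblem that matters among many identically distributed ones, nest this
construction once for each round, and apply round elimination~\cite{mnsw,sv}.
By the chain rule, a short message says almost nothing about a typical
subproblem, and so it can be manufactured from the others. In our setting the
subproblems are the $d$ subtrees hanging from a vertex, and the edges of the
triangle are hidden among the edges that lead to them.

In both \cite{blp} and \cite{as}, each round reduces the size of the instance
to a fixed power of itself, which limits the argument to $O(\log\log n)$
rounds. We avoid this by using elimination differently. What we manufacture
from the unused subtrees is a small quantum system that represents all earlier
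rounds at once. This shows that a vertex of high degree can be simulated by a
machine that serves its edges in any order, letting one run many rounds ahead
of another. In a triangle of such machines, the edge opposite a vertex can be
postponed until that vertex has finished, and so the vertex cannot tell that
the edge exists.

\section{Preliminaries}

A \emph{quantum \congest\ algorithm} with \emph{bandwidth} $b\ge\log n$ runs on
a simple $n$-vertex graph whose vertices have distinct identifiers from
$[n^3]$. Each vertex knows $n$, its own identifier, and those of its neighbors.
The vertices share a random string but no entanglement. In each of $r\ge1$
rounds, every vertex performs an arbitrary quantum operation and sends $b$
qubits along each incident edge. At the end, each vertex may raise an
\emph{alarm}. The algorithm \emph{detects} a graph $H$ iff, with probability at
least $2/3$, some vertex raises an alarm when the network has $H$ as a subgraph
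and no vertex does so otherwise.

Most of our argument concerns a simpler model that has neither identifiers nor
shared randomness. In a \emph{protocol} with $R$ steps and $b$-qubit messages,
each vertex has a finite memory and, for each incident edge or \emph{port}, a
$b$-qubit message register $M$. All registers start in the state $|0\rangle$.
A step has two parts:
\begin{itemize}
\item the two message registers on each edge are swapped;
\item each vertex applies to its memory and its message registers a unitary
that depends only on its degree and the number of the step.
\end{itemize}
After step $R$, each vertex measures its memory to decide whether to raise an
alarm. Random choices and intermediate measurements are carried out coherently
in the memory. We require that each vertex begin by drawing a uniformly random
ordering of its ports and thereafter refer to them only through that ordering.
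The way a vertex's ports were originally numbered therefore affects nothing
except its own record of the ordering.

Protocols are \emph{local} (see, e.g.,~\cite{gkm}). The state of the registers
at a set $S$ of vertices, up to step $R$, is determined by the ball of radius
$R$ about $S$ together with the degrees of the vertices in that ball. Sets
whose balls are pairwise disjoint raise alarms independently.

All Hilbert spaces are finite-dimensional, and logarithms are base 2. A state
$\sigma$ on $X^{\otimes d}$ is \emph{exchangeable} iff it is invariant under
permutations of the factors; $\sigma^{(k)}$ then denotes its marginal on any
$k$ of them. The fidelity and the Bures distance of two states are
\[
\Fid(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1,\qquad
\beta(\rho,\sigma)=\sqrt{2-2\Fid(\rho,\sigma)}.
\]
We use the following standard facts~\cite{watrous}. The function $\beta$ is a
metric that does not increase under quantum channels, and
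$\beta(\rho,\sigma)^2$ is convex in $\rho$. The probabilities of a measurement
outcome under $\rho$ and $\sigma$ differ by at most $\beta(\rho,\sigma)$.
By \emph{Uhlmann's theorem}, if $\psi$ and $\phi$ purify $\rho$ and $\sigma$
using the same auxiliary space, then
$\beta(\rho,\sigma)=\min_U\|U\psi-\phi\|$, where $U$ ranges over the unitaries
on that space. Quantum mutual information obeys the chain rule and satisfies
$I(Z;C)\le2\log\dim Z$.

\section{Round Elimination}

The next lemma takes the place of the round elimination lemma of~\cite{blp}.
It combines the chain rule with the recovery theorem of Fawzi and
Renner~\cite{fr}, in the manner of work on extendible states~\cite{bh,lw}. The
short proof is given in the appendix.

\begin{lemma}\label{lem:elim}
For every state $\rho$ on $Z\otimes C_1\otimes\cdots\otimes C_m$ there are a
$j$ with $0\le j<m$ and a channel $\Gamma$ from $C_1\cdots C_j$ to $Z$ such that
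\[
\beta\big((\Gamma\otimes\id)\,\rho_{C_1\cdots C_{j+1}},\ \rho_{ZC_{j+1}}\big)
\le\sqrt{(2\log\dim Z)/m}.
\]
\end{lemma}

One should think of $Z$ as a short message and of the $C_i$ as many
subproblems. For some subproblem, $Z$ adds almost nothing to what the earlier
ones reveal about it. Someone who holds only those earlier subproblems can then
produce a substitute for $Z$.

We also need the following consequence. If two large families of systems look
as though they were drawn from a single population, then a small system is
correlated with the members of both families in nearly the same way.

\begin{lemma}\label{lem:families}
Let $\rho$ be a state on $Z\otimes A_1\cdots A_\ell\otimes B_1\cdots B_\ell$,
where all the $A_i$ and $B_i$ are copies of one space. Suppose that $\rho$ is
invariant under permutations of the $A_i$ and under permutations of the $B_i$,
and that its marginal on the $A_i$ and $B_i$ is within distance $\zeta$ of an
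exchangeable state $\kappa$ on $2\ell$ systems. Then
\[
\beta(\rho_{ZA_1},\rho_{ZB_1})\le2\sqrt{(2\log\dim Z)/\ell}+2\zeta .
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:elim} with $C_i=A_iB_i$, and let
$\eta=\sqrt{(2\log\dim Z)/\ell}$. Discarding $B_{j+1}$ shows that
$\rho_{ZA_{j+1}}$ is within $\eta$ of
$(\Gamma\otimes\id)\rho_{C_1\cdots C_jA_{j+1}}$, and hence within $\eta+\zeta$
of $(\Gamma\otimes\id)\kappa^{(2j+1)}$. Discarding $A_{j+1}$ instead shows that
$\rho_{ZB_{j+1}}$ is within $\eta+\zeta$ of the same state. By invariance we
may replace the index $j+1$ by $1$.
\end{proof}

\section{Bounded-Round Protocols Cannot See Short Cycles}

Throughout this section we fix a protocol with $R$ steps and $b$-qubit
messages. We also fix a connected simple graph $F$, the \emph{core}, with $f$
edges and minimum degree at least 2. Thus $F$ has at most $f$ vertices, each of
degree at most $f$. The main example is the triangle.

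\subsubsection*{The Hard Instances}

A \emph{branch} is a complete $(d-1)$-ary tree of height $2R$ whose root has
one additional, dangling edge. Ports are numbered in the same way in all
branches. We compare two graphs in which every vertex other than a leaf has
degree $d$.
\begin{itemize}
\item The tree $\calT$ consists of a \emph{center} with $d$ branches attached.
\item The graph $F^+$ is obtained from $F$ by attaching $d-q$ branches to each
vertex of degree $q$.
\end{itemize}
The \emph{cluster} of a core vertex $v$ of degree $q$ consists of $v$ and its
branches. We identify it with the center of $\calT$ and its last $d-q$
branches, so that the edges of $F$ at $v$ become ports $1,\ldots,q$.

Our goal is to show that no cluster can tell which of the two graphs it is in.

\begin{theorem}\label{thm:core}
Let $0<\delta<1$ and $d\ge(2^{fR}b/\delta)^{46}$. Let $S$ be a set of vertices
in one cluster. Then the probabilities in $F^+$ and in $\calT$ that some vertex
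of $S$ raises an alarm differ by at most $\delta$.
\end{theorem}

\subsubsection*{Branches as Small Systems}

Regard a branch as a single party. Its message register $M$ is the root's
register on the dangling edge, and all its other registers form its memory. In
step $t$, after the swap on the dangling edge, the branch applies a fixed
unitary. Let $K_0$ be spanned by the initial memory state. Let $K_t$ be the
smallest subspace of the memory such that this unitary maps $K_{t-1}\otimes M$
into $K_t\otimes M$, and write
\[
N_t:K_{t-1}\otimes M\to K_t\otimes M
\]
for the resulting isometry. Whatever the branch is attached to, its memory lies
in $K_t$ after step $t$. Also $\dim K_t\le2^{2b}\dim K_{t-1}$, since $K_t$ is
spanned by the images of $K_{t-1}$ under the $2^{2b}$ blocks of $N_t$.

Let $Q_t=K_t\otimes M$ be the space of the whole branch. Let $P_t=Q_t\otimes M$
also include the \emph{outer} register at the other end of the dangling edge.
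We call a copy of $P_t$ a \emph{port at time $t$}. For $t=0$ we take $P_0$ to be
just the one-dimensional space spanned by the initial state. Then
\[
\log\dim P_t\le s:=4Rb\qquad\mbox{for }0\le t\le R .
\]
For $t\ge1$ there are two channels into $Q_t$:
\begin{itemize}
\item $\alpha_t:P_{t-1}\to Q_t$ swaps the two message registers, applies $N_t$,
and discards the outer register;
\item $\pi_t:P_t\to Q_t$ just discards the outer register.
\end{itemize}

Let $\sigma_t$ be the state on $P_t^{\otimes d}$ of the $d$ ports of the center
of $\calT$ after step $t$. It is exchangeable, because the branches are
identical and the center orders its ports at random. The center's unitary in
step $t$ does not affect the state of the branches, so
\begin{equation}\label{eq:kappa}
\alpha_t^{\otimes d}(\sigma_{t-1})=\pi_t^{\otimes d}(\sigma_t)=:\kappa_t .
\end{equation}

\subsubsection*{Ports at Different Times}

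In a real execution all ports are at the same time. We now construct joint
states for ports at different times. For $\bt=(t_1,\ldots,t_q)$ let
$P_\bt=P_{t_1}\otimes\cdots\otimes P_{t_q}$, and let $\one_i$ be the $i$-th
unit vector. A superscript $[i]$ on a channel means that it acts on the $i$-th
factor.

\begin{lemma}\label{lem:times}
Let $q\ge2$, $0<\eps<1$, and $d\ge2^{19}q^2R^3s^3/\eps^6$. There are states
$\rho^\bt$ on $P_\bt$, for $\bt\in\{0,\ldots,R\}^q$, such that
\begin{enumerate}
\item[(i)] $\rho^{(t,\ldots,t)}=\sigma_t^{(q)}$ and
$\rho^{t\one_i}=\sigma_t^{(1)}$ for all $t$ and $i$;
\item[(ii)] $\beta\big(\alpha_{t_i}^{[i]}\rho^{\bt-\one_i},\
\pi_{t_i}^{[i]}\rho^{\bt}\big)\le\eps$ whenever $t_i\ge1$.
\end{enumerate}
\end{lemma}

Condition (ii) says that advancing one port by a step has almost no effect on
the other ports, even on those that are already far ahead of it.

\begin{proof}
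Put
\[
k=\lceil32qs/\eps^2\rceil+q-1,\qquad m=\lceil128R^3ks/\eps^2\rceil,\qquad
\eta=\sqrt{2Rks/m}.
\]
Then $\eta\le\eps/(8R)$. Since $k\le33qs/\eps^2$ and $m\le129R^3ks/\eps^2$, the
hypothesis gives $d\ge2mk$. The proof has two stages.

\paragraph{Gluing the times together.}
Let the \emph{group} $Y_t=P_t^{\otimes k}$ consist of $k$ ports at time $t$.
We construct a state $\omega$ on $Y_0\otimes\cdots\otimes Y_R$ satisfying
\begin{align}
\beta\big(\omega_{Y_t},\ \sigma_t^{(k)}\big)&\le R\eta
&&\mbox{for }0\le t\le R,\label{eq:a}\\
\beta\big((\alpha_t^{\otimes k}\otimes\pi_t^{\otimes k})\,
\omega_{Y_{t-1}Y_t},\ \kappa_t^{(2k)}\big)&\le R\eta
&&\mbox{for }1\le t\le R.\label{eq:b}
\end{align}
We do so through states $\omega_t$ on $Y_0,\ldots,Y_t$ and a \emph{pool} of $mk$
further ports at time $t$. In $\omega_t$, the group $Y_t$ and the pool together
will be exactly in the state $\sigma_t^{(k+mk)}$. We start with
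$\omega_0=\sigma_0^{(k+mk)}$.

Given $\omega_{t-1}$, let $Z=Y_0\cdots Y_{t-1}$, so that $\log\dim Z\le Rks$.
Apply $\alpha_t$ to each port in the pool and divide the results into blocks
$C_1,\ldots,C_m$ of $k$ systems each. By (\ref{eq:kappa}), the blocks are in
the state $\kappa_t^{(mk)}$. Lemma~\ref{lem:elim} gives $j<m$ and a channel
$\Gamma$ such that
\[
\beta\big((\Gamma\otimes\id)\,\kappa_t^{(jk+k)},\ \xi\big)\le\eta,
\]
where $\xi$ is the state of $ZC_{j+1}$.

To define $\omega_t$, start afresh from $\sigma_t$. Pass its first $jk$ ports
through $\pi_t^{\otimes jk}$ and then through $\Gamma$, and call the output
$Z$. Let the next $k$ ports be $Y_t$, let the following $mk$ be the new pool,
and discard the rest. There are enough ports because $d\ge2mk$, and $Y_t$ and
the pool have the required state. By (\ref{eq:kappa}),
\[
\beta\big((\id_Z\otimes\pi_t^{\otimes k})\,(\omega_t)_{ZY_t},\ \xi\big)\le\eta .
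\]

This has two consequences. First, the marginals of $\omega_{t-1}$ and
$\omega_t$ on $Z$ are within $\eta$ of each other. Second, in $\omega_{t-1}$
the group $Y_{t-1}$ and the ports of block $j+1$ were in the state
$\sigma_{t-1}^{(2k)}$. Applying $\alpha_t^{\otimes k}$ to $Y_{t-1}$ in $\xi$
therefore leaves $Y_{t-1}C_{j+1}$ in the state $\kappa_t^{(2k)}$. Thus in
$\omega_t$ the distance in (\ref{eq:a}) is $0$ and the distance in (\ref{eq:b})
is at most $\eta$, and each later stage adds at most $\eta$ to either one.

Let $\omega$ be $\omega_R$ without its pool, averaged over all permutations of
the ports within each group. The states $\sigma_t$ and $\kappa_t$ are
exchangeable and $\beta^2$ is convex, so (\ref{eq:a}) and (\ref{eq:b}) still
hold after averaging.

\paragraph{Selecting $q$ ports.}
Let $\hat\rho^\bt$ be the marginal of $\omega$ obtained by selecting port
number $i$ from group $Y_{t_i}$ for each $i\in[q]$. These are $q$ distinct
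ports even if some of the $t_i$ coincide.

Fix $\bt$ and $i$ with $t_i\ge1$. We apply Lemma~\ref{lem:families} with
$\ell=k-q+1$. Let $Z$ consist of the selected ports other than the $i$-th, so
that $\log\dim Z\le qs$. Let $A_1,\ldots,A_\ell$ be the images under
$\alpha_{t_i}$ of the ports numbered $i,q+1,\ldots,k$ in $Y_{t_i-1}$. Let
$B_1,\ldots,B_\ell$ be the images under $\pi_{t_i}$ of the ports with the same
numbers in $Y_{t_i}$. None of these ports belongs to $Z$, so the required
invariance holds, and (\ref{eq:b}) lets us take $\zeta=R\eta$. Hence
\[
\beta\big(\alpha_{t_i}^{[i]}\hat\rho^{\bt-\one_i},\
\pi_{t_i}^{[i]}\hat\rho^{\bt}\big)
\le2\sqrt{2qs/\ell}+2R\eta\le\eps/2+2R\eta .
\]
For the vectors $\bt$ that appear in (i), let $\rho^\bt$ be the state
prescribed there. By (\ref{eq:a}), and because $P_0$ is one-dimensional, it is
within $R\eta$ of $\hat\rho^\bt$. For all other $\bt$ let
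$\rho^\bt=\hat\rho^\bt$. The distance in (ii) is then at most
$\eps/2+4R\eta\le\eps$.
\end{proof}

\subsubsection*{Replacing Clusters by Machines}

From now on let
\[
\eps=\frac{\delta}{16f^2R^2\,2^{fR}} .
\]
Writing $x=2^{fR}b/\delta\ge8$, we have $2^{19}\le x^7$, $f^2R^3\le x^3$,
$s\le x^2$, and $1/\eps\le x^5$. The hypothesis $d\ge x^{46}$ of
Theorem~\ref{thm:core} therefore lets us apply Lemma~\ref{lem:times} for every
degree $q$ that occurs in $F$.

We turn the states $\rho^\bt$ into a \emph{machine} with $q$ ports. Using
Uhlmann's theorem to realize a causality condition in this way is a familiar
device~\cite{esw,jrs,nt}. The machine has a memory space $W$, and its message
registers $M_1,\ldots,M_q$ are the outer registers of the $q$ ports. We take
$W$ large enough for the choices below and identify all initial memory states
with $|0\rangle\in W$. For each $\bt$ we choose a purification
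$\Psi^\bt\in W\otimes P_\bt$ of $\rho^\bt$.
\begin{itemize}
\item \emph{On the diagonal}, where $\bt=(t,\ldots,t)$, we embed the memory of
the cluster in $W$ and let $\Psi^\bt$ be the actual state of $\calT$ after step
$t$. Let $D_t$ be a unitary on $W\otimes M_1\cdots M_q$ that extends the action
of the cluster in step $t$, after the swaps on ports $1,\ldots,q$.
\item \emph{On an axis}, where $\bt=t\one_i$, we join two branches by their
dangling edges and let $\Psi^\bt$ be their state after step $t$. One of them
plays the role of the machine: its memory $K_t$ is embedded in $W$ and its
message register is $M_i$. Within distance $R$, the root of this branch looks
just like the center of $\calT$ as seen from one port. By locality, $\Psi^\bt$
therefore purifies $\sigma_t^{(1)}$.
\item Elsewhere, the purification is arbitrary.
\end{itemize}
Since $q\ge2$, the diagonal and the axes meet only at $\bt=0$, where all the
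definitions give the initial state.

Let $\Sigma_i$ be the swap on port $i$, and suppose that $t_i<R$. Leaving out
$W\otimes M_i$, the vectors $N^{[i]}_{t_i+1}\Sigma_i\Psi^\bt$ and
$\Psi^{\bt+\one_i}$ have marginals $\alpha^{[i]}_{t_i+1}\rho^\bt$ and
$\pi^{[i]}_{t_i+1}\rho^{\bt+\one_i}$. By Lemma~\ref{lem:times}(ii) and
Uhlmann's theorem, there is a unitary $U_i^\bt$ on $W\otimes M_i$ with
\begin{equation}\label{eq:move}
\big\|U_i^\bt\,N^{[i]}_{t_i+1}\,\Sigma_i\,\Psi^\bt-\Psi^{\bt+\one_i}\big\|
\le\eps .
\end{equation}
For $\bt=t\one_i$ we take $U_i^\bt$ to be a unitary extension of $N_{t+1}$,
which satisfies (\ref{eq:move}) with no error. Thus \emph{a machine that has
used only one of its ports behaves exactly like a branch.}

Now place a machine of the appropriate degree at each vertex of $F$. Each edge
$e$ has its own clock $\tau_e\in\{0,\ldots,R\}$, and $\tau_v$ denotes the vector
of clocks on the edges at $v$. A \emph{move} on $e=\{u,v\}$ swaps the two
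message registers of $e$, applies $U_e^{\tau_u}$ at $u$ and $U_e^{\tau_v}$ at
$v$, and increments $\tau_e$. A \emph{schedule} is a sequence $w$ of edges in
which no edge occurs more than $R$ times. We write $\Phi_w$ for the vector
obtained from the initial state by making the moves of $w$. The clocks after
$w$ record how many times each edge occurs in it.

The \emph{view} of $v$ is the reduced state of its memory together with the
message registers at the far ends of its edges. A vector $\Phi$ with clocks
$\tau$ is \emph{$\lambda$-faithful at $v$} iff this view is within distance
$\lambda$ of the corresponding marginal of $\Psi^{\tau_v}$, namely its marginal
on $W$ and the message registers of the $q$ branches. A unit vector at
Euclidean distance $a$ from a $\lambda$-faithful one, with the same clocks, is
$(\lambda+a)$-faithful.

Say that a schedule \emph{favors} $v$ iff all its moves on edges at $v$ come
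before all its other moves.

\begin{lemma}\label{lem:favor}
If $w$ favors $v$, then $\Phi_w$ is $fR\eps$-faithful at $v$.
\end{lemma}

\begin{proof}
During the first part of $w$, each neighbor of $v$ uses only its port to $v$
and so behaves exactly like a branch. There are at most $fR$ moves in this
part, so by (\ref{eq:move}) the resulting vector is within $fR\eps$ of
$\Psi^{\tau_v}$, with all remaining registers in their initial state. The later
moves do not act on any register in the view of $v$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\Phi$, with clocks $\tau$, be $\lambda$-faithful at $v$. Let $J$ be a set
of ports of $v$ whose clocks are below $R$, and let $\Sigma_J$ be the product of
their swaps. Let $X$ be the product of the unitaries $U^\bt_i$ that advance
each port of $J$ once, in some order, starting from $\tau_v$. Let $X'$ be
another such product or, if $J$ contains all ports of $v$ and
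$\tau_v=(t,\ldots,t)$, the unitary $D_{t+1}$. Then
\[
\|(X-X')\,\Sigma_J\,\Phi\|\le2|J|\eps+2\lambda .
\]
\end{lemma}

\begin{proof}
First consider $\Psi^{\tau_v}$ in place of $\Phi$. Let $N_J$ apply the next
branch isometry on each port in $J$. It preserves norms and commutes with $X$
and $X'$. Moreover, a unitary $U_i^\bt$ commutes with the swaps and branch
isometries of the other ports. By (\ref{eq:move}), both
$XN_J\Sigma_J\Psi^{\tau_v}$ and $X'N_J\Sigma_J\Psi^{\tau_v}$ are therefore
within $|J|\eps$ of $\Psi^{\bt'}$, where $\bt'=\tau_v+\sum_{i\in J}\one_i$. (For
$X'=D_{t+1}$ there is no error.) Hence
$\|(X-X')\Sigma_J\Psi^{\tau_v}\|\le2|J|\eps$.

The operator $O=\Sigma_J(X-X')\Sigma_J$ has norm at most 2 and acts only on the
registers in the view of $v$. Thus $\|O\Phi\|$ depends only on that view. The
views in $\Phi$ and $\Psi^{\tau_v}$ have purifications at distance at most
$\lambda$, so $\|O\Phi\|\le\|O\Psi^{\tau_v}\|+2\lambda$.
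\end{proof}

\subsubsection*{The Induction}

A schedule that uses every edge cannot favor all three vertices of a triangle.
We get around this by showing that the order of the moves hardly matters.

\begin{lemma}\label{lem:order}
If $w$ and $w'$ are schedules of length $\ell$ that end with the same clocks,
then $\|\Phi_w-\Phi_{w'}\|\le(2^\ell-1)\cdot4fR\eps$.
\end{lemma}

\begin{proof}
Let $a_\ell$ be the largest such distance for length $\ell$. Clearly
$a_0=a_1=0$, so it is enough to show that $a_\ell\le2a_{\ell-1}+4fR\eps$. If
$w$ and $w'$ end with the same edge, then their last moves are the same unitary
and the distance is at most $a_{\ell-1}$.

Otherwise they end with distinct edges $e$ and $e'$, respectively. Choose a
schedule $z$ of length $\ell-2$ such that $zee'$ ends with the same clocks as
$w$. If $e$ and $e'$ share a vertex $v$, choose $z$ so that it favors $v$. By
the previous case,
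\[
\|\Phi_w-\Phi_{ze'e}\|\le a_{\ell-1}\qquad\mbox{and}\qquad
\|\Phi_{w'}-\Phi_{zee'}\|\le a_{\ell-1}.
\]
It remains to compare $\Phi_{zee'}$ with $\Phi_{ze'e}$. They are equal if $e$
and $e'$ are disjoint. If the edges share $v$, their other endpoints are
distinct, and the unitaries applied at those endpoints are the same in either
order. The distance is then $\|(X-X')\Sigma_J\Phi_z\|$, where $J=\{e,e'\}$ and
$X,X'$ are the two ways of advancing these ports at $v$. By
Lemmas~\ref{lem:favor} and~\ref{lem:local}, this is at most
$4\eps+2fR\eps\le4fR\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Any schedule has length at most $fR$ and can be reordered to favor any given
vertex. By Lemmas~\ref{lem:favor} and~\ref{lem:order}, every $\Phi_w$ is
therefore $\lambda$-faithful at every vertex, where
\[
\lambda=2^{fR}\cdot4fR\eps .
\]

Let $\Phi^t$ be the actual state of $F^+$ after step $t$, with the memory of
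each cluster embedded in the space $W$ of its machine. Let $w_t$ consist of $t$
passes through the edges of $F$ in a fixed order, and let $\Sigma$ be the
product of the swaps on all edges of $F$. Then
\[
\Phi^{t+1}=\Big(\bigotimes_v D_{t+1}\Big)\Sigma\,\Phi^t
\qquad\mbox{and}\qquad
\Phi_{w_{t+1}}=\Big(\bigotimes_v X_v\Big)\Sigma\,\Phi_{w_t},
\]
where $X_v$ advances each port of $v$ once. The second equation holds because
the swap on an edge commutes with the moves on all other edges. Replace $X_v$
by $D_{t+1}$ at one vertex at a time and apply Lemma~\ref{lem:local} to
$\Phi_{w_t}$. This gives
\[
\|\Phi^{t+1}-\Phi_{w_{t+1}}\|\le\|\Phi^t-\Phi_{w_t}\|+f(2f\eps+2\lambda)
\le\|\Phi^t-\Phi_{w_t}\|+3f\lambda .
\]
Hence $\Phi^R$ is within $3fR\lambda$ of $\Phi_{w_R}$. Since
$4fR\lambda=\delta$, it is $\delta$-faithful at every vertex. Finally,
$\Psi^{(R,\ldots,R)}$ is the actual final state of $\calT$, and the alarms in a
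cluster are decided by a measurement of its memory.
\end{proof}

\section{Quantum \congest\ Algorithms and Triangles}

We first pass from algorithms to protocols, at a cost of two extra steps.

\begin{lemma}\label{lem:reduce}
Suppose that an $r$-round algorithm with bandwidth $b\ge\log n$ detects $H$ on
a class of $n$-vertex graphs, and let $R\ge r+2$. Then there is a distribution
over protocols with $R$ steps and $3b$-qubit messages that detects $H$ with
error at most $1/3+1/n$ on every graph in that class.
\end{lemma}

\begin{proof}
Each value of the shared random string gives one protocol. In step 1, every
vertex orders its ports at random, draws a uniform identifier from $[n^3]$, and
writes it in all its message registers. In step 2 it learns the identifiers of
its neighbors and prepares the algorithm's first messages. It then follows the
algorithm, receives the last messages in step $r+2$, and is idle afterward. A
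vertex that sees a repeated identifier behaves in some fixed way. The
identifiers are all distinct except with probability at most $1/n$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $H$ be a fixed connected graph that contains a cycle. Any quantum \congest\
algorithm with bandwidth $b\ge\log n$ that detects $H$ on connected $n$-vertex
graphs uses
\[
r=\Omega\big(\min\{\sqrt{\log n},\ \log_b n\}\big)
\]
rounds. When $H$ is the triangle, this holds even if the algorithm is only
required to be correct on connected graphs with at most one cycle.
\end{theorem}

\begin{proof}
Let $F$ be obtained from $H$ by repeatedly deleting vertices of degree 1. It is
connected and has minimum degree at least 2; let $f$ be its number of edges.
Put
\[
R=r+|V(H)|,\qquad\delta=\frac1{12f},\qquad
d=\big(2^{fR}\cdot3b/\delta\big)^{46},
\]
and take the random protocol given by Lemma~\ref{lem:reduce}. Since $H$ consists
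of $F$ with trees attached, and $d$ and $R$ both exceed $|V(H)|$, the graph
$F^+$ contains $H$.

A branch has at most $d^{2R}$ vertices, so $F^+$ and $12f$ copies of $\calT$
have at most $25fd^{2R+1}$ vertices in all. Suppose that $n$ is at least this
large. Join these pieces by edges between leaves so as to connect them without
creating a new cycle, and hang the remaining vertices from a leaf as a path.
Call the resulting $n$-vertex graph $G$. Let $G^-$ be the tree obtained from $G$
by deleting the edges of $F$ that lie outside some spanning tree of $F$. Then
$G$ contains $H$ and $G^-$ does not. If $H$ is the triangle, $G$ has exactly one
cycle.

Let $S$ be the set of vertices of $G$ within distance $R$ of $F$. The ball of
radius $R$ about the complement of $S$ avoids $F$. By locality, an alarm is
raised outside $S$ with the same probability in $G$ as in $G^-$, and this is at
most $1/3+1/n$.

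It remains to bound the probability that there is an alarm in $S$ but none
outside it. Fix the protocol. Let $p$ be the probability that some vertex
within distance $R$ of the center of $\calT$ raises an alarm. Consider $S$
together with the $12f$ sets of vertices within distance $R$ of the centers of
the copies of $\calT$. The balls of radius $R$ about these sets are disjoint
and do not reach the leaves, which are at distance $2R+1$ from $F$ or from a
center. The sets therefore raise alarms independently, and they do so just as
in $F^+$ and $\calT$. By Theorem~\ref{thm:core}, applied to each of the at most
$f$ clusters, there is an alarm in $S$ with probability at most $f(p+\delta)$.
The probability in question is thus at most
\[
f(p+\delta)(1-p)^{12f}\le\frac{f}{12f}+f\delta=\frac16 ,
\]
where we used $p(1-p)^c\le1/c$.

Averaging over protocols, an alarm is raised in $G$ with probability at most
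$1/2+1/n$. This is less than $2/3-1/n$, a contradiction. Therefore
$n<25fd^{2R+1}$. Since $R=O(r)$ and $\log d=O(r+\log b)$, we obtain
$r(r+\log b)=\Omega(\log n)$, which gives the stated bound.
\end{proof}

\subsection*{Patterns that can be detected in constant time}

Korhonen and Rybicki~\cite{kr} showed that every fixed tree can be detected in
$O(1)$ rounds by a deterministic classical algorithm with bandwidth
$O(\log n)$. Together with Theorem~\ref{thm:main}, this gives the following
dichotomy.

\begin{corollary}
Let $H$ be a fixed connected graph. In the quantum \congest\ model with
bandwidth $O(\log n)$, detecting $H$ takes $O(1)$ rounds if $H$ is a tree and
$\Omega(\sqrt{\log n})$ rounds otherwise.
\end{corollary}

For planar networks there is a simple upper bound for triangles. It is the
algorithm of~\cite{kr}, based on the decomposition of Barenboim and
Elkin~\cite{be}, with the degree threshold adjusted to the bandwidth.

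\begin{proposition}\label{prop:upper}
For $\log n\le b\le n$, a deterministic classical algorithm with bandwidth $b$
detects triangles in planar graphs in $O(\log_b n)$ rounds.
\end{proposition}

\begin{proof}
Let $g=\lceil\sqrt b\,\rceil$. In each round, every vertex that has at most $6g$
remaining neighbors retires and announces that it has done so. A planar graph
has average degree less than 6, so at most a $1/g$ fraction of the remaining
vertices survive the round. All vertices therefore retire within
$O(\log_b n)$ rounds.

Each vertex then sends to all its neighbors the identifiers of the at most $6g$
neighbors that remained at the start of the round in which it retired. This
takes $O(1+g(\log n)/b)=O(\log_b n)$ rounds. A vertex raises an alarm iff it
receives the identifier of one of its own neighbors, which can happen only in a
triangle. Conversely, in any triangle, a vertex that retires no later than the
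other two lists both of them.
\end{proof}

A connected graph with at most one cycle is planar, so we obtain:

\begin{corollary}
For $2^{\sqrt{\log n}}\le b\le n$, the round complexity of triangle detection in
planar graphs is $\Theta(\log_b n)$, for quantum and classical algorithms alike.
\end{corollary}

\section{Beyond $\sqrt{\log n}$ Rounds}

At bandwidth $O(\log n)$ our bound does not match
Proposition~\ref{prop:upper}, and it does not reach the $\Omega(\log n)$ that
Assadi and Sundaresan~\cite{as} propose as a realistic goal for general graphs.
The first of these gaps has a single source. Lemma~\ref{lem:times} needs the
degree to be only polynomial in $R$, $b$, and $1/\eps$. Lemma~\ref{lem:order},
however, doubles the error with each move, and this forces the degree to be
$2^{\Omega(R)}$. A version of that lemma with polynomial loss would give
$\Omega(\log n/\log\log n)$ rounds. Proposition~\ref{prop:upper} shows that any
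larger bound would require different hard instances.

Our argument also uses the absence of prior entanglement. It treats each branch
as a system that starts in a pure state and interacts with the rest of the
network through a single edge. We do not know how to extend it to vertices that
share an arbitrary entangled state before the network is revealed.

We conjecture that quantum algorithms need $\Omega(\log n/\log\log n)$ rounds to
detect a triangle in a planar network, with or without such entanglement.

\appendix
\section{Proof of Lemma~\ref{lem:elim}}

We use the following theorem of Fawzi and Renner~\cite{fr}.

\begin{proposition}\label{prop:fr}
For every state $\rho$ on $Z\otimes B\otimes C$ there is a channel
$\mathcal R$ from $B$ to $ZB$ such that
\[
\Fid\big(\rho_{ZBC},\ (\mathcal R\otimes\id_C)\rho_{BC}\big)
\ge2^{-I(Z;C|B)/2}.
\]
\end{proposition}

By the chain rule,
\[
\sum_{j=0}^{m-1}I(Z;C_{j+1}\mid C_1\cdots C_j)=I(Z;C_1\cdots C_m)
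\le2\log\dim Z .
\]
Choose a $j$ whose term $I_j$ is at most $(2\log\dim Z)/m$. Apply
Proposition~\ref{prop:fr} with $B=C_1\cdots C_j$, which is trivial if $j=0$,
and with $C=C_{j+1}$. We obtain
\[
\beta\big(\rho_{ZBC},\ (\mathcal R\otimes\id_C)\rho_{BC}\big)^2
\le2\big(1-2^{-I_j/2}\big)\le I_j .
\]
Let $\Gamma$ apply $\mathcal R$ and then discard $B$. Discarding a system does
not increase $\beta$, so $\Gamma$ satisfies the bound in the lemma. \qed

\end{document}
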